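\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title[Attenuation of plurisubharmonic singularities]
{Minimal integrals on fibers and attenuation of plurisubharmonic singularities in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we show that in every dimension the singularities of a plurisubharmonic function become, on a modification with terminal singularities, a divisor plus a remainder with arbitrarily small Lelong numbers. The proof rests on a uniform strong openness property for differences of plurisubharmonic functions, with an optimal exponent, which we obtain by comparing minimal $L^1$ and $L^2$ integrals on fibers.
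\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi\not\equiv-\infty$ be a plurisubharmonic (psh) function near the origin $o\in\C^n$, with Lelong number $\nu(\varphi,o)$. Recall that the multiplier ideal sheaf $\I(\varphi)$ consists of the holomorphic germs $f$ with $|f|^2e^{-\varphi}$ locally integrable. Guan-Zhou \cite{GZSOC} proved the strong openness property $\I(\varphi)=\bigcup_{p>1}\I(p\varphi)$.

Two properties of minimal $L^2$ integrals lie behind the quantitative theory of these sheaves: Guan's concavity \cite{Guan}, and Berndtsson's log-plurisubharmonicity of fiberwise Bergman kernels \cite{Be}. Bao-Guan-Yuan \cite{BGY} compared the two. They showed that log-convexity can fail for general minimal $L^2$ integrals, in particular when the weight is only a difference of psh functions.

For analytic singularities, strong openness is immediate from Hironaka's theorem, which turns $\varphi$ into a divisor. A general psh function has no log resolution. On surfaces there is the following substitute, called attenuation of singularities.

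\begin{theorem}[\cite{FJ,Guedj}, see also \cite{BM}]\label{thm:surface}
Let $\varphi$ be psh near $o\in\C^2$, and let $\varepsilon>0$. After finitely many point blow-ups, the pull-back of $dd^c\varphi$ near $o$ is the sum of an effective divisor and a closed positive current whose Lelong numbers are all at most $\varepsilon$.
\end{theorem}

This leads to the following problem (see \cite{FJ,Guedj}, and compare \cite{DGZ}).

\begin{problem}\label{q:att}
Can psh singularities be attenuated in dimension $n\ge3$?
\end{problem}

It does not suffice to resolve $\I(2m\varphi)$ for large $m$. The error along an exceptional divisor is then bounded only by its log discrepancy divided by $m$, and the log discrepancies grow with $m$.

In this article, we give an affirmative answer to Problem \ref{q:att} on modifications with terminal singularities. We deduce it from a uniform strong openness property for differences of psh functions. That property comes from a boundedness theorem for valuations, whose proof supplies a substitute for the missing log-convexity.

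Let us fix some notation. A prime divisor $E$ over a manifold $X$ is a prime divisor on a smooth modification $Z$ of $X$. Its center is its image in $X$, and its log discrepancy is $A(E):=1+\ord_E(K_{Z/X})$. We write $\ord_E(\varphi)$ for the generic Lelong number along $E$ of the pull-back of $\varphi$. A divisorial valuation is a multiple $w=c\ord_E$ with $c>0$, and $A(w)$, $w(\varphi)$ are defined by homogeneity. For psh functions $u$ and $\varphi$, put
$$a_{u,\varphi}(w):=A(w)+w(u)-w(\varphi),\qquad a_{u,\varphi}(E):=a_{u,\varphi}(\ord_E).$$
The maximal ideal of $\mathcal{O}_o$ is denoted by $\m$. For an ideal $\mathfrak a$, $|\mathfrak a|$ is the largest modulus of finitely many local generators. No psh function below is identically $-\infty$.

\subsection{Attenuation on terminal models}

A normal variety $Y$ has terminal singularities if $K_Y$ is $\Q$-Cartier and every exceptional divisor over $Y$ has positive discrepancy. Such a variety is smooth in codimension two. Its canonical measure is locally $dV_Y=|\omega\wedge\bar\omega|^{1/r}$, where $\omega$ generates $rK_Y$. The Lelong number of a quasi-psh function $\theta$ at $y\in Y$ is $\sup\{c\ge0:\theta\le c\log|\m_y|+O(1)\}$. If $rD$ is a Cartier divisor with local equation $f$, we write $\log|s_D|=\frac1r\log|f|$.

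The main result is the following.

\begin{theorem}\label{thm:att}
Let $\varphi$ be a quasi-psh function on an $n$-dimensional projective manifold $X$, and let $p$ be a positive integer. Then there are a projective modification $\pi:Y\to X$, where $Y$ has terminal singularities, and an effective $\Q$-Cartier $\Q$-divisor $D$ on $Y$, such that locally on $Y$
$$\varphi\circ\pi=\log|s_D|+\tilde\varphi,$$
where $\tilde\varphi$ is quasi-psh and $e^{-2p\tilde\varphi}$ is locally integrable with respect to $dV_Y$. In particular, the Lelong number of $\tilde\varphi$ is at most $n/p$ at every point of $Y$.

The same holds for a psh germ at $o\in\C^n$, with $X$ a small neighborhood of $o$.
\end{theorem}

\begin{remark}
Terminal surfaces are smooth, so the case $n=2$ is Theorem \ref{thm:surface}. For $n\ge3$ we do not prove that $Y$ can be taken smooth, since resolving $Y$ may increase the Lelong numbers of the remainder. That form of Problem \ref{q:att} remains open.
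\end{remark}

By an example of Nakayama \cite{Na}, a big line bundle may have no Zariski decomposition on any modification. Theorem \ref{thm:att} gives an approximate decomposition which, unlike Fujita approximation, loses no sections.

\begin{corollary}\label{cor:zariski}
Let $L$ be a pseudoeffective line bundle on a projective manifold $X$, and let $\varepsilon>0$. There are $\pi:Y\to X$ and $D$ as in Theorem \ref{thm:att} such that

$(1)$ $\pi^*\mathrm{div}(s)\ge kD$ for every $k\ge1$ and every nonzero $s\in H^0(X,kL)$;

$(2)$ $\pi^*L-D$ has a semipositive singular metric whose Lelong numbers are all at most $\varepsilon$.
\end{corollary}

\subsection{A uniform strong openness property}

The next theorem turns an absolute lower bound for $a_{u,\varphi}$ into a bound proportional to the log discrepancy.

\begin{theorem}\label{thm:uniform}
For positive integers $n$ and $N$ there is a computable constant $\kappa=\kappa(n,N)>0$ with the following property. Let $u,\varphi$ be psh near $o\in\C^n$ with $\nu(u,o),\nu(\varphi,o)\le N$, and let $\varepsilon\in(0,1]$. If $a_{u,\varphi}(E)\ge\varepsilon$ for every prime divisor $E$ with center $o$, then
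$$a_{u,\varphi}(E)\ge\kappa\,\varepsilon^nA(E)$$
for every prime divisor $E$ with $A(E)\le N\ord_E(\m)$.
\end{theorem}

For $u=0$ and algebraic $\varphi$, with an unspecified constant in place of $\kappa\varepsilon^n$, this is a local form of Birkar's theorem \cite[Theorem 1.8]{Bi}, a main step in the boundedness of Fano varieties. Birkar's proof uses the boundedness of complements and requires an effective boundary. The function $u$ plays the role of a negative part of the boundary with arbitrary coefficients, and the proof of Theorem \ref{thm:att} needs it.

The exponent $n$ is optimal.

\begin{example}\label{ex:sharp}
Let $n\ge2$. Let $\xi_1,\dots,\xi_n>0$ have sum $1$, with $(\xi_2,\dots,\xi_n)$ badly approximable. For $0<\delta\le\frac12$, take $u=0$ and $\varphi=(1-\delta)\log\max_i|z_i|^{1/\xi_i}$. Then $a_{u,\varphi}(E)\ge c\,\delta^{1/n}$ for all $E$ with center $o$, where $c>0$ depends only on $\xi$. But $a_{u,\varphi}(E)/A(E)\to\delta$ along a sequence of divisors with $A(E)/\ord_E(\m)\to1/\min_i\xi_i$.
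\end{example}

We also obtain a criterion for the higher integrability of quotients of weights.

\begin{corollary}\label{cor:open}
Let $u,\varphi$ be psh near $o$. The following statements are equivalent:

$(1)$ $e^{2p(u-\varphi)}$ is integrable near $o$ for some $p>1$;

$(2)$ there is $\varepsilon\in(0,1]$ such that $a_{u,\varphi}(E)\ge\varepsilon$ for all prime divisors $E$ over a neighborhood of $o$.

If moreover $\nu(u,o)\le N$ and $\varphi\ge N\log|z|+O(1)$, then one can take $p=1+\kappa'\varepsilon^n$, where $\kappa'>0$ depends only on $n$ and $N$.
\end{corollary}

\subsection{Valuations of bounded degree}

Let $\V_n$ be the set of divisorial valuations $w$ of $\C(z_1,\dots,z_n)$ with $w(z_1)=1$ and $w(z_i)\ge\frac12$ for all $i$. Every divisorial valuation with center $o$ belongs to $\V_n$ after rescaling and reordering the coordinates. We say that $w$ has \emph{degree at most $d$} if there are polynomials $f_1=z_1,f_2,\dots,f_n$ of degree at most $d$ such that
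\begin{equation}\label{eq:monomial}
w\Big(\sum_\alpha c_\alpha f^\alpha\Big)=\min\Big\{\sum_i\alpha_iw(f_i):c_\alpha\ne0\Big\}
\end{equation}
for all finite sums with $c_\alpha\in\C$.

\begin{theorem}\label{thm:bounded}
For positive integers $n$ and $N$ there is a computable integer $d=d(n,N)$ with the following property. Let $u,\varphi$ be psh near $o\in\C^n$ with $\nu(u,o),\nu(\varphi,o)\le N$. Let $v\in\V_n$ satisfy $v(\m)=1$ and $A(v)\le N$, and let $\eta>0$. Then there is $w\in\V_n$ of degree at most $d$ such that $A(w)\le d$ and
$$a_{u,\varphi}(w)\le a_{u,\varphi}(v)+\eta.$$
\end{theorem}

Minimization problems of this kind were studied by Jonsson-Musta\c{t}\u{a} \cite{JM}. For $u=0$, bounded families of valuations were obtained from complements by Birkar \cite{Bi} and Xu \cite{Xu}.

Our proof is an induction on $n$. The logarithm of the fiber integral $\int e^{2(u-\varphi)}$ is in general neither psh nor plurisuperharmonic. We bound it from below by comparing minimal $L^1$ and $L^2$ integrals on the fibers. The bound is a difference of psh functions with controlled Lelong numbers, and it is sharp along one prescribed valuation of the base.

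\section{Preparations}

This section collects the lemmas needed later.

\subsection{Some lemmas about psh functions and minimal integrals}

For a quasi-psh function $\varphi$, put $\varphi_m:=\frac1m\log|\I(2m\varphi)|$.

\begin{lemma}[see \cite{De,DEL,Sk}]\label{l:demailly}
Locally, the following statements hold.

$(1)$ $\varphi\le\varphi_m+O(1)$ and $\varphi_{2m}\le\varphi_m+O(1)$.

$(2)$ $e^{2m(\varphi_m-\varphi)}$ is integrable.

$(3)$ $w(\varphi)-A(w)/m\le w(\varphi_m)\le w(\varphi)$ for every divisorial valuation $w$.

$(4)$ $w(\varphi)\le\nu(\varphi,x)A(w)$ for every point $x$ of the center of $w$.
\end{lemma}

Suppose that $u$ and $\varphi$ have analytic singularities, i.e. are of the form $c\log|\mathfrak a|$. Let $\mu:Z\to X$ be a common log resolution, with simple normal crossing divisor $\sum D_i$ containing the exceptional locus. For every prime divisor $E$ over $X$ there are integers $k_0\ge0$ and $k_i=\ord_E(D_i)\ge0$, not all zero, such that
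\begin{equation}\label{eq:snc}
A(E)=k_0+\sum_ik_iA(D_i),\qquad \ord_E(u)=\sum_ik_i\ord_{D_i}(u),
\end{equation}
and likewise for $\varphi$. For $s>0$, the function $e^{2(u-\varphi)/s}$ is integrable near $x$ if and only if $sA(D_i)+\ord_{D_i}(u)-\ord_{D_i}(\varphi)>0$ whenever $x\in\mu(D_i)$.

We recall the optimal $L^2$ extension theorem over the unit disc $\mathbb D$.

\begin{theorem}[\cite{Bl,GZopt}]\label{thm:OT}
Let $\Phi$ be psh on $\mathbb D\times\C$, and let $g$ be an entire function. Then $g$ has a holomorphic extension $G$ from $\{0\}\times\C$ to $\mathbb D\times\C$ with
$$\frac1\pi\int_{\mathbb D\times\C}|G|^2e^{-\Phi}\le\int_\C|g|^2e^{-\Phi(0,\cdot)}.$$
\end{theorem}

Let $n\ge2$. Write $z=(z',\zeta)\in\C^{n-1}\times\C$ and $U:=\{z_1\ne0\}\subset\C^{n-1}$. A \emph{weight of order $k\in\mathbb Z_{>0}$} is a continuous real-valued psh function $\Phi$ on $U\times\C$ with $\Phi=k\log(1+|\zeta|)+O(1)$, locally uniformly in $z'$. For $p\in\{1,2\}$, put
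$$\|g\|_{z'}^p:=\int_\C|g|^pe^{-\Phi(z',\cdot)}.$$
The entire functions of finite norm form the space $V$ of polynomials of degree less than $(k-2)/p$. For $\xi\in V^*$, the dual norm $\|\xi\|_{z'}$ is related to a minimal $L^p$ integral by $\|\xi\|_{z'}^{-p}=\inf\{\|g\|_{z'}^p:\xi(g)=1\}$.

The following lemma is a form of results of Berndtsson \cite{Be} and Berndtsson-P\u{a}un \cite{BP}. We prove it by the method of \cite{GZopt}.

\begin{lemma}\label{l:psh}
The function $(z',\xi)\mapsto\log\|\xi\|_{z'}$ is psh on $U\times V^*$.
\end{lemma}

\begin{proof}
The norms are continuous. Take an affine disc $(z'(\tau),\xi(\tau))$, $|\tau|\le1$, and $g\in V$ with $\|g\|_{z'(0)}=1$ and $\xi(0)(g)=\|\xi(0)\|_{z'(0)}$. For an extension $G$ of $g$, let $I(G)$ be the mean of $\|G(\tau,\cdot)\|^p_{z'(\tau)}$ over $\mathbb D$. The constant extension has $I(G)<+\infty$.

We have $\inf_GI(G)\le1$. For $p=2$ this is Theorem \ref{thm:OT}. For $p=1$, that theorem with the weight $\Phi+\log|G|$ and the Cauchy-Schwarz inequality give an extension $G'$ with $I(G')\le I(G)^{1/2}$, and we iterate.

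If $I(G)<+\infty$, then $G$ is a holomorphic map from $\mathbb D$ to $V$. The mean value inequality for $\log|\xi(\tau)(G(\tau,\cdot))|$ and Jensen's inequality give
$$\log\|\xi(0)\|_{z'(0)}\le\frac1\pi\int_{\mathbb D}\log\|\xi(\tau)\|_{z'(\tau)}+\frac1p\log I(G).$$
Taking the infimum over $G$ proves the lemma.
\end{proof}

\begin{lemma}\label{l:dc}
Let $\Phi_1,\Phi_2$ be weights with $\Phi_p\le k\log(1+|z|)+O(1)$ on all of $U\times\C$. Let $(V_p,\|\cdot\|_p)$ be the $L^p$ space of $\Phi_p$, and assume that $0\ne V_2\subset V_1$. Then there are psh functions $\theta_1,\theta_2$ on $\C^{n-1}$, with Lelong numbers at most $k^2$, such that
$$\log\sup_{0\ne g\in V_2}\frac{\|g\|_1}{\|g\|_2}=\theta_1-\theta_2+O(1)\quad\text{on }U.$$
\end{lemma}

\begin{proof}
Let $r:=\dim V_1\le k$, so that $\Phi_1$ has order $r+2$. Put $B(z',\zeta):=\sup\{|g(\zeta)|:\|g\|_1\le1\}$. By Lemma \ref{l:psh}, $\Phi_1+\log B$ is a weight. Its order is $2r+1$, so its $L^2$ space is $V_1$. Denote this Hermitian norm by $\|\cdot\|'$.

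An Auerbach basis $g_1,\dots,g_r$ of $(V_1,\|\cdot\|_1)$ gives $B\le\sum|g_i|$, hence $\int_\C Be^{-\Phi_1}\le r$. By $|g|\le B\|g\|_1$ and the Cauchy-Schwarz inequality,
$$\|g\|'\le\|g\|_1\le\sqrt r\,\|g\|'.$$
Thus, up to a bounded factor, the supremum in the statement is the norm of the inclusion $\iota\in V_2^*\otimes V_1$ for the Hermitian norms $\|\cdot\|_2$ and $\|\cdot\|'$.

Fix a generator $e$ of $\det V_1^*$. Under the isometry $V_1\otimes\det V_1^*\cong\bigwedge^{r-1}V_1^*$, the tensor $\iota\otimes e$ becomes a constant tensor $\sigma\in V_2^*\otimes\bigwedge^{r-1}V_1^*$, and $\|\iota\|=\|\sigma\|/\|e\|$. Put $\theta_1:=\log\|\sigma\|$ and $\theta_2:=\log\|e\|$.

By Lemma \ref{l:psh}, the Hermitian metrics on $V_1^*$ and $V_2^*$ are Griffiths seminegative. This property passes to tensor and exterior products, as one sees by smoothing the metrics by convolution. Hence $\theta_1$ and $\theta_2$ are psh on $U$.

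Restricting the integrals to $|\zeta|<1$ shows that every constant element of $V_p^*$ has norm $O((1+|z'|)^k)$ on $U$. So $\theta_i\le rk\log(1+|z'|)+O(1)$. Therefore $\theta_i$ extends to a psh function on $\C^{n-1}$, with Lelong numbers at most $rk$.
\end{proof}

\subsection{Some results on valuations of fibers}

Let $w'\in\V_{n-1}$, and fix an extension of $w'$ to the algebraic closure $\K$ of $\C(z')$. A \emph{disc over $w'$} is a set
$$\Delta=\Delta(s,\rho):=\{s'\in\K:w'(s'-s)\ge\rho\},\qquad s\in\K,\ \rho=\rho(\Delta)\in\Q.$$
Two discs are nested or disjoint. A disc defines a valuation of $\K[\zeta]$ by
$$w_\Delta\Big(\sum_jc_j(\zeta-s)^j\Big):=\min_j\big(w'(c_j)+j\rho\big).$$
Let $n_P(\Delta)$ be the number of roots of $P\in\K[\zeta]\setminus\{0\}$ in $\Delta$, counted with multiplicity. We recall three standard facts.

(a) The restrictions of the $w_\Delta$ to $\C(z)$ are exactly the divisorial extensions of $w'$, and $A(w_\Delta)=A(w')+\rho(\Delta)$. Here $A(E):=1+\ord_E(dz_1\wedge\dots\wedge dz_n)$ also for divisors at infinity. The formula holds because $dz'\wedge d\zeta=dz'\wedge d(\zeta-s)$, and because this logarithmic order of a top form is unchanged under finite field extensions.

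(b) The function $\rho\mapsto w_{\Delta(s,\rho)}(P)$ is continuous and piecewise linear, with left derivative $n_P(\Delta(s,\rho))$.

(c) The graded ring of $w_\Delta$ on $\K[\zeta]$ is the polynomial ring $(\gr\K)[T]$, where $T$ is the initial form of $\zeta-s$. The initial form $\ini(P)$ has degree $n_P(\Delta)$ in $T$. If this degree is positive, then $\ini(\partial_\zeta P)=\partial_T\ini(P)$.

For $\theta=\sum_jc_j\log\max_i|P_{ij}|$, with real $c_j$ and $P_{ij}\in\K[\zeta]\setminus\{0\}$, put $w_\Delta(\theta):=\sum_jc_j\min_iw_\Delta(P_{ij})$. Choose a smooth variety $M$ whose function field is a finite extension of $\C(z')$ containing the coefficients of the $P_{ij}$, and on which $w'$ is given by a prime divisor $E'$. The following asymptotic formula is well known (compare \cite{BJ}).

\begin{lemma}\label{l:fiber}
Assume that $\int_\C e^{2\theta}$ converges over a general point of $M$. Then $\lambda:=\min_\Delta(\rho(\Delta)+w_\Delta(\theta))$ is attained. As the base point tends to a general point of $E'$,
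$$\frac12\log\int_\C e^{2\theta}=(\lambda+o(1))\log|z_1|.$$
\end{lemma}

\begin{proof}
Let $(t,t')$ be coordinates at a general point of $E'=\{t=0\}$, and let $\omega:=d\zeta\wedge d\log t\wedge dt'$. Take a log resolution of $M\times\mathbb P^1$ for $t$, $\omega$ and the ideals $(P_{ij})_i$. The fiber over our point is covered by finitely many charts $(x,y,t')$ in which $t=x^ky^l$ with $k\ge1$, $l\ge0$, and
$$e^{2\theta}|\omega|^2\asymp|x|^{2\alpha}|y|^{2\beta}|d\log x\wedge d\log y\wedge dt'|^2.$$
If $l=0$, then $\beta>0$ by the convergence assumption, and we put $\beta/l:=+\infty$. In polar coordinates, the chart contributes $|t|^{2\min(\alpha/k,\beta/l)+o(1)}$ to the fiber integral.

If $w=w_\Delta$ has center meeting the chart, then $\rho(\Delta)$ is the logarithmic order of $\omega$. As in \eqref{eq:snc}, we get $\rho(\Delta)+w(\theta)\ge\alpha w(x)+\beta w(y)$, with equality for the components of $\{t=0\}$. Since $kw(x)+lw(y)=w'(t)$, the number $\lambda/w'(t)$ is the least of the numbers $\min(\alpha/k,\beta/l)$. Finally, $\log|t|=w'(t)\log|z_1|+O(1)$.
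\end{proof}

The next lemma says that a disc containing a fixed proportion of the roots of some polynomial contains a root of a polynomial of bounded degree.

\begin{lemma}\label{l:root}
Let $w'\in\V_{n-1}$ have degree at most $d$, let $\Delta$ be a disc over $w'$, and let $N$ be a positive integer. Assume that some nonzero $P\in\C[z]$ satisfies $n_P(\Delta)\ge1$ and $\deg P\le Nn_P(\Delta)$. Then $w_\Delta$ has degree at most $k:=\max\{d,n!(N+1)^n\}$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:monomial} says that the initial forms of the $f_i$ are algebraically independent over $\C$. Let $f_1,\dots,f_{n-1}$ be such polynomials for $w'$. By (c), it suffices to find a nonzero polynomial $f_n$ of degree at most $k$ with a root in $\Delta$. Assume that there is none.

Let $W_j$ be the $\C$-span of the initial forms of the polynomials of degree at most $j$. It is the graded space of a finite filtration of the space of these polynomials, so $\dim W_j=\binom{n+j}{n}$. Also $W_iW_j\subset W_{i+j}$.

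By assumption, $W:=W_k$ lies in the domain $\gr\K$, whose transcendence degree is at most $n-1$. It contains $1,\ini(f_1),\dots,\ini(f_{n-1})$. Thus $\bigoplus_iW^i$ is the homogeneous coordinate ring of an irreducible nondegenerate variety of dimension $n-1$ in $\mathbb P^{\dim W-1}$. Its degree $e$ exceeds its codimension, so
$$e\ge\binom{n+k}{n}-n+1\ge\frac{k^n}{n!}.$$

Let $i$ be a multiple of $n_P(\Delta)$, and let $Q$ be the power of $P$ with $n_Q(\Delta)=ik$. Then $\deg Q\le Nik$. By (c), the forms $\ini(\partial_\zeta^jQ)$, $0\le j\le ik$, have distinct degrees in $T$. Hence the sum $\sum_jW^i\ini(\partial_\zeta^jQ)$ is direct. It lies in $W_{(N+1)ik}$, so
$$ik\dim W^i\le\binom{n+(N+1)ik}{n}.$$
As $\dim W^i\sim e\,i^{n-1}/(n-1)!$, letting $i\to\infty$ gives $e\le(N+1)^nk^{n-1}/n$. Thus $k\le(n-1)!(N+1)^n$, a contradiction.
\end{proof}

\subsection{Diophantine approximation and terminal models}

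Diophantine approximation of valuations is a familiar tool (see \cite{LX}). We need a version whose constants depend only on the degree.

\begin{lemma}\label{l:dirichlet}
There is $C=C(n,d)\ge1$ with the following property. Let $w\in\V_n$ have degree at most $d$, let $H\ge C$ be an integer, and let $\mathcal G\subset\mathcal O_o\setminus\{0\}$ be finite. Then there are a prime divisor $E$ with center $o$ and an integer $1\le q\le CH^{n-1}$ such that
$$|A(E)-qA(w)|\le\frac CH,\qquad|\ord_E(g)-qw(g)|\le\frac CHw(g)\quad(g\in\mathcal G).$$
\end{lemma}

\begin{proof}
Let $f_1=z_1,f_2,\dots,f_n$ be as in \eqref{eq:monomial}. By B\'ezout's theorem, $[\C(z):\C(f)]\le d^n$. For $\gamma\in\mathbb R^n$, let $v_\gamma$ be the monomial valuation of $\C(f)$ with $v_\gamma(f_i)=\gamma_i$. Then $w$ extends $v_{\gamma^0}$, where $\gamma^0_i:=w(f_i)$. We use the maximum norm on $\mathbb R^n$.

\emph{Step 1.} Let $g\ne0$ be a polynomial of degree at most $e$, where $e\ge1$, and put $k:=(nd+1)^n+1$. The $k(ke)^n$ products $f^\alpha g^j$ with $0\le\alpha_i<ke$ and $0\le j<k$ have degree less than $(nd+1)ke$, so they are linearly dependent. This gives a nontrivial relation $\sum_jP_j(f)g^j=0$ with $\deg P_j\le nke$. For any extension of $v_\gamma$, two nonzero terms of the relation have the same value. So the value of $g$ is given by one of the finitely many functions
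\begin{equation}\label{eq:lip}
\gamma\mapsto\frac{v_\gamma(P_j)-v_\gamma(P_l)}{l-j}.
\end{equation}
These have Lipschitz constant at most $C_1e$, where $C_1:=2nk$.

\emph{Step 2.} Let $g_1,\dots,g_r$ be nonzero polynomials of degrees at most $e_1,\dots,e_r\ge1$, and let $\gamma^1\in\mathbb R^n$. We show that $v_{\gamma^1}$ has an extension $w_1$ to $\C(z)$ with
\begin{equation}\label{eq:lift}
|w_1(g_j)-w(g_j)|\le C_1e_j|\gamma^1-\gamma^0|\quad\text{for all }j.
\end{equation}
Let $\Gamma$ be the Galois group of a Galois closure of $\C(z)/\C(f)$, and let $\tilde w$ extend $v_\gamma$ to that closure. The multiset
$$\Lambda(\gamma):=\big\{(\tilde w(\sigma g_1),\dots,\tilde w(\sigma g_r)):\sigma\in\Gamma\big\}\subset\mathbb R^r$$
does not depend on $\tilde w$, since all extensions are conjugate. For $\beta\in\mathbb Z_{\ge0}^r$, its image under $\langle\beta,\cdot\rangle$ is read off from the Newton polygon of $\prod_\sigma(T-\sigma g^\beta)\in\C(f)[T]$, and so is continuous in $\gamma$. Hence all moments of $\Lambda(\gamma)$ are continuous, and so is $\Lambda(\gamma)$.

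Consider the points $\gamma$ of the segment $[\gamma^0,\gamma^1]$ for which some $\lambda\in\Lambda(\gamma)$ satisfies $|\lambda_j-w(g_j)|\le C_1e_j|\gamma-\gamma^0|$ for all $j$. They form a closed set containing $\gamma^0$. Let $\gamma$ be its last point, with corresponding $\lambda$. For $\gamma'$ close to $\gamma$, some $\lambda'\in\Lambda(\gamma')$ is close to $\lambda$. There are only finitely many functions \eqref{eq:lip}, so the one that gives $\lambda_j'$ at $\gamma'$ must give $\lambda_j$ at $\gamma$. Thus $|\lambda'_j-\lambda_j|\le C_1e_j|\gamma'-\gamma|$. This forces $\gamma=\gamma^1$, and proves \eqref{eq:lift}.

\emph{Step 3.} By Dirichlet's theorem, there are an integer $1\le q_0\le H^{n-1}$ and $\gamma^1\in q_0^{-1}\mathbb Z^n$ with $\gamma^1_1=1$ and $|\gamma^1-\gamma^0|\le1/(q_0H)$. Apply Step 2 to $z_1,\dots,z_n$, to the Jacobian $J$ of $f$, and to the Taylor polynomial $\hat g$ of order $\lfloor8w(g)\rfloor$ of each nonunit $g\in\mathcal G$. Note that $w(\hat g)=w(g)$.

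If $C$ is large, then $w_1(z_i)\ge\frac14$ and $w_1(\hat g)\le2w(g)<w_1(g-\hat g)$. So $w_1$ has center $o$, and $w_1(g)=w_1(\hat g)$. As $w_1$ extends the divisorial valuation $v_{\gamma^1}$, we have $qw_1=\ord_E$ for a prime divisor $E$ and an integer $1\le q\le d^nq_0$.

The form $d\log f_1\wedge\dots\wedge d\log f_n$ has a simple pole along every toric divisor, hence along every divisor above one in a finite extension. Therefore $A(w)=\sum\gamma^0_i-w(J)$ and $A(w_1)=\sum\gamma^1_i-w_1(J)$. Since $q|\gamma^1-\gamma^0|\le d^n/H$, the lemma follows from \eqref{eq:lift}.
\end{proof}

In the rest of this section, $X$ is a projective manifold, or a Stein neighborhood of $o\in\C^n$ that we may shrink. We recall the existence of relative minimal models, combined with the base point free theorem.

\begin{theorem}[\cite{BCHM}; see \cite{Fu,DHP} for the analytic case]\label{thm:mmp}
Let $Z\to X$ be a projective modification with $Z$ smooth, and let $B$ be an effective $\Q$-divisor with $(Z,B)$ klt. Then there is a projective modification $Y\to X$, with $Y$ normal and $\Q$-factorial (over $o$ in the local case), such that:

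$(1)$ $Z\dashrightarrow Y$ extracts no divisor, and $K_Y+B_Y$ is semiample over $X$, where $B_Y$ is the image of $B$;

$(2)$ each discrepancy of $(Y,B_Y)$ is at least the corresponding one of $(Z,B)$, and it is larger for the divisors of $Z$ that are contracted.
\end{theorem}

\begin{lemma}\label{l:terminal}
Let $\mathfrak a$ be a nonzero ideal on $X$, and let $\alpha\in\Q_{>0}$. There is a projective modification $\pi:Y\to X$ with $Y$ terminal, on which $G:=\sum_{E\subset Y}\ord_E(\mathfrak a)E$ is $\Q$-Cartier, and there is a function $u=\frac1l\log|\mathfrak q|$ with $\mathfrak q$ an ideal on $X$, such that:

$(1)$ $u\circ\pi=\log|s_\Theta|+O(1)$, where $\Theta:=\alpha G-K_{Y/X}$;

$(2)$ $A(E)+\ord_E(u)-\alpha\ord_E(\mathfrak a)\ge1$ for every prime divisor $E$ over $X$;

$(3)$ if $u'=\frac1{l'}\log|\mathfrak q'|$ also satisfies $(2)$, then $\ord_E(u')\ge\ord_E(u)$ for every $E$.
\end{lemma}

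\begin{proof}
Let $\mu:Z\to X$ be a projective log resolution, with $\mathfrak a\mathcal O_Z=\mathcal O_Z(-G_Z)$. Take $k\ge2$ with $k\alpha\in\mathbb Z$. Let $kB_0$ be the divisor of a general section of $\mathfrak a^{k\alpha}$, twisted by a sufficiently ample line bundle in the projective case. By Bertini's theorem, $\mu^*B_0=\alpha G_Z+B$, where $kB$ is smooth and has no $\mu$-exceptional component.

Apply Theorem \ref{thm:mmp} to $(Z,B)$. Divisors exceptional over $Z$ have positive discrepancy for $(Z,B)$. Contracted divisors of $Z$ are $\mu$-exceptional, so they have discrepancy $0$ for $(Z,B)$. Hence all exceptional divisors over $Y$ have positive discrepancy for $(Y,B_Y)$, and $Y$ is terminal.

Since $\pi^*B_0=\alpha G+B_Y$, the divisor $-\Theta$ is semiample over $X$. As $\pi_*\Theta\ge0$, the negativity lemma gives $\Theta\ge0$. So $(1)$ holds with $\mathfrak q:=\pi_*\mathcal O_Y(-l\Theta)$ for a sufficiently divisible $l$.

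The comparison of discrepancies reads $\ord_E(K_{Z/X}-\alpha G_Z)\ge-\ord_E(\Theta)$. Together with $A(E)\ge1+\ord_E(K_{Z/X})$, it gives $(2)$.

Finally, the coefficient of a prime divisor $E\subset Y$ in $\Theta$ is $\alpha\ord_E(\mathfrak a)-A(E)+1$. So every local section $f$ of $\mathfrak q'$ has $\mathrm{div}(f\circ\pi)\ge l'\Theta$. This inequality of $\Q$-Cartier divisors is preserved by pull-back, which proves $(3)$.
\end{proof}

\section{Proof of Theorem \ref{thm:bounded}}

We argue by induction on $n$. For $n=1$, take $w=v$. Let $n\ge2$ and $\eta\le1$, and write $a:=a_{u,\varphi}$. The proof has five steps.

\emph{Step 1. Reduction to polynomials.} Put
$$L:=2N^2+N+1,\qquad N_1:=N^2+2L+2,$$
and choose $m$ with $(N+L)/m\le\eta/2$. An ideal of $\mathcal O_o$ containing $\m^k$ is generated by the monomials of degree $k$ together with polynomials of smaller degree. Using such generators, define on all of $\C^n$
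$$\varphi^*:=\tfrac1m\log\big|\I(2m\varphi)_o+\m^{N^2m}\big|,\qquad u^*:=\tfrac1m\log\big|\I(2mu)_o+\m^{2Lm}\big|,$$
$$\psi:=\varphi^*+(2L+2)\log\max\{|z_1|,|\zeta|\}.$$
Then $u^*$ and $\psi$ are weights of orders $2L$ and $N_1$. Moreover $\psi=\frac1m\log\max_i|Q_i|$ for polynomials $Q_i$ with $\deg Q_i\le N_1m$.

For $w=w_\Delta$, where $\Delta$ is a disc over some $w'\in\V_{n-1}$, put
\begin{align*}
\tilde a(w)&:=A(w)+w(u^*)-w(\psi)+2L+2\\
&\phantom{:}=A(w)+w(u^*)-w(\varphi^*)+(2L+2)\max\{0,1-w(\zeta)\}.
\end{align*}
The restriction $v'$ of $v$ to $\C(z')$ belongs to $\V_{n-1}$, so $\tilde a(v)$ is defined. By Lemma \ref{l:demailly}, we have $v(u),v(\varphi)\le N^2$, and
\begin{equation}\label{eq:av}
\tilde a(v)\le a(v)+N/m,\qquad\tilde a(v)\le N+N^2.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\tilde a(w)\le\tilde a(v)+1\ \Longrightarrow\ w\in\V_n,\quad A(w)\le L,\quad a(w)\le\tilde a(w)+L/m.
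\end{equation}
The hypothesis gives $\tilde a(w)+N^2\le L$. Put $\tau:=w(\zeta)$. We have $A(w)\ge\rho(\Delta)\ge\tau$, $w(u^*)\ge2L\min\{0,\tau\}$, and $w(\varphi^*)\le N^2w(z_1)=N^2$. If $\tau\le\frac12$, then
$$\tilde a(w)+N^2\ge(2L+1)\min\{0,\tau\}+(2L+2)(1-\tau)\ge L+1,$$
which is impossible. So $w\in\V_n$, and $A(w)+w(u^*)\le L$. In particular $w(u^*)<2Lw(\m)$, hence $w(u^*)=w(u_m)\ge w(u)-L/m$. As $w(\varphi^*)\le w(\varphi)$, the claim follows.

\emph{Step 2. The minimum on a fiber.} For $w'\in\V_{n-1}$, put
$$\lambda(w'):=\min_{\Delta}\big(\rho(\Delta)+w_\Delta(u^*)-w_\Delta(\psi)\big),$$
where $\Delta$ runs over the discs over $w'$. The integral $I(z'):=\int_\C e^{2(u^*-\psi)}$ converges on $U$, so the minimum is attained by Lemma \ref{l:fiber}. By (a),
\begin{equation}\label{eq:fibermin}
\min_\Delta\tilde a(w_\Delta)=A(w')+\lambda(w')+2L+2.
\end{equation}
Let $\Delta$ be a minimizing disc. If we lower $\rho(\Delta)$ by a small $t>0$, then $w_\Delta(u^*)$ does not increase, so $w_\Delta(\psi)$ must drop by at least $t$. By (b), there is therefore $Q\in\{Q_i\}$ with
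\begin{equation}\label{eq:thick}
w_\Delta(Q)=m\,w_\Delta(\psi),\qquad n_Q(\Delta)\ge m.
\end{equation}

\emph{Step 3. A peak polynomial.} In this step all discs are over $v'$. Let $\Delta_0$ be a minimizing disc, and put $w_0:=w_{\Delta_0}$. By \eqref{eq:claim}, $w_0\in\V_n$, so the rational number $\ell:=w_0(\psi)$ lies in $[0,N_1]$. Put
$$\psi_0:=\max\{\psi,\ell\log|z_1|\}.$$
We construct a nonzero $g\in\K[\zeta]$ of degree at most $2L+2N_1-2$ such that
$$F(\Delta):=\rho(\Delta)+w_\Delta(g)-w_\Delta(u^*)-2w_\Delta(\psi_0)$$
attains its minimum at $\Delta_0$.

Take $Q$ as in \eqref{eq:thick} for $\Delta_0$. Write $Q=Q'Q''$ in $\K[\zeta]$, where $Q'$ is monic of degree $k\ge m$ with all roots in $\Delta_0$, and $Q''$ has no root in $\Delta_0$. Let $h(\Delta)$ be the value of $\rho$ on the smallest disc containing $\Delta\cup\Delta_0$. The number $w_\Delta(Q'')+kh(\Delta)$ equals $m\ell$ if $\Delta\subset\Delta_0$, and equals $w_\Delta(Q)$ otherwise. In both cases it is at least $m\,w_\Delta(\psi_0)$.

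Among the polynomials defining $u^*$, choose $P$ with $w_0(P)=m\,w_0(u^*)$, and put $R:=P(Q'')^2$. Then, for any $g$,
$$F(\Delta)\ge F_0(\Delta):=\rho(\Delta)+w_\Delta(g)-\frac1mw_\Delta(R)-\frac{2k}mh(\Delta),$$
with equality at $\Delta_0$.

Since discs are nested or disjoint, the roots of $R$ can be listed, with multiplicity, so that the roots in any disc are consecutive. Let $g$ be the monic polynomial whose roots are the terms number $m,2m,3m,\dots$ of this list. Then
$$\deg g\le\tfrac1m\deg_\zeta R\le2L+2(N_1-1),\qquad\big|n_g(\Delta)-\tfrac1mn_R(\Delta)\big|<1\quad\text{for all }\Delta.$$
To go from $\Delta_0$ to a disc $\Delta$, first enlarge $\Delta_0$ to the smallest disc containing both, and then shrink that disc to $\Delta$. On the first part $h=\rho$, so (b) gives $dF_0/d\rho<2-2k/m\le0$, while $\rho$ decreases. On the second part $h$ is constant, so $dF_0/d\rho>0$, while $\rho$ increases. Thus $F(\Delta)\ge F_0(\Delta)\ge F_0(\Delta_0)=F(\Delta_0)$.

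\emph{Step 4. Comparison of $L^1$ and $L^2$ integrals.} Apply Lemma \ref{l:dc} to
$$\Phi_1:=2\psi_0+\psi,\qquad\Phi_2:=2u^*+4\psi_0.$$
Both are at most $6N_1\log(1+|z|)+O(1)$. The spaces $V_1$ and $V_2$ consist of the polynomials of degree at most $3N_1-3$ and $2L+2N_1-2$ respectively, so $V_2\subset V_1$. We obtain psh functions $\theta_1,\theta_2$ on $\C^{n-1}$, with Lelong numbers at most $N_2:=36N_1^2$.

By the Cauchy-Schwarz inequality, $\|\cdot\|_1\le I^{1/2}\|\cdot\|_2$ on $V_2$. Hence $\theta_1\le\theta_2+\frac12\log I+O(1)$. By Lemma \ref{l:fiber} and the comparison of Lelong numbers,
\begin{equation}\label{eq:upper}
w'(\theta_1)-w'(\theta_2)\ge\lambda(w')\quad\text{for all }w'\in\V_{n-1}.
\end{equation}

Next, take a variety $M$ as in Lemma \ref{l:fiber} for $v'$, on which the coefficients of $g$ are rational functions. Near a general point of the divisor of $v'$, and off that divisor, $g$ takes values in $V_2\setminus\{0\}$. Lemma \ref{l:fiber} gives $\log\|g\|_p=(\lambda_p+o(1))\log|z_1|$ there, where
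\begin{align*}
\lambda_2&=\min_\Delta F(\Delta)=F(\Delta_0),\\
\lambda_1&=\min_\Delta\big(F(\Delta)+\rho(\Delta)+w_\Delta(u^*)-w_\Delta(\psi)\big)=F(\Delta_0)+\lambda(v').
\end{align*}
Thus $\theta_1-\theta_2\ge(\lambda(v')+o(1))\log|z_1|$ near that point, which gives
\begin{equation}\label{eq:touch}
v'(\theta_1)-v'(\theta_2)\le\lambda(v').
\end{equation}

\emph{Step 5. The induction.} We have $v'(z_i)\ge1$ for $i<n$, and $A(v')\le A(v)-v(\zeta)\le N$ by (a). Apply the induction hypothesis to $\theta_1,\theta_2$ and $v'$. We get $w'\in\V_{n-1}$ of degree at most $d(n-1,N_2)$ with $a_{\theta_1,\theta_2}(w')\le a_{\theta_1,\theta_2}(v')+\eta/2$. By \eqref{eq:upper} and \eqref{eq:touch},
$$A(w')+\lambda(w')\le A(v')+\lambda(v')+\eta/2.$$
Let $w:=w_\Delta$ for a minimizing disc $\Delta$ over $w'$. By \eqref{eq:fibermin}, $\tilde a(w)\le\tilde a(v)+\eta/2$. Then \eqref{eq:claim} and \eqref{eq:av} give $w\in\V_n$, $A(w)\le L$ and $a(w)\le a(v)+\eta$. By \eqref{eq:thick} and Lemma \ref{l:root}, $w$ has degree at most
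$$d(n,N):=\max\big\{d(n-1,N_2),\ n!(N_1+1)^n\big\}.$$
This number exceeds $L$, and the proof is complete. \qed

\section{Proofs of Theorem \ref{thm:uniform}, Example \ref{ex:sharp} and Corollary \ref{cor:open}}

We first combine Theorem \ref{thm:bounded} with Diophantine approximation.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Write $a:=a_{u,\varphi}$. Let $E_0$ satisfy $A(E_0)\le N\ord_{E_0}(\m)$, and put $v:=\ord_{E_0}/\ord_{E_0}(\m)$. After reordering the coordinates, $v\in\V_n$. For $\eta>0$, let $w$ and $d$ be given by Theorem \ref{thm:bounded}. Then $a(w)>0$, and $w(u),w(\varphi)\le Nd$.

Let $C=C(n,d)$ be as in Lemma \ref{l:dirichlet}, and put $H:=\lceil2C(1+2Nd)/\varepsilon\rceil$. Apply that lemma to generators of $\I(2mu)_o$ and $\I(2m\varphi)_o$. The resulting $E$ and $q$ satisfy $A(E)\le qd+1$ and
$$a_{u_m,\varphi_m}(E)\le q\,a_{u_m,\varphi_m}(w)+\frac CH(1+2Nd)\le q\,a_{u_m,\varphi_m}(w)+\frac\varepsilon2.$$
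By Lemma \ref{l:demailly}, $|a-a_{u_m,\varphi_m}|\le A/m$. Hence
$$\varepsilon\le a(E)\le q\,a(w)+\frac\varepsilon2+\frac{2qd+1}m.$$
Since $q\le CH^{n-1}$, letting $m\to\infty$ gives $a(v)+\eta\ge a(w)\ge\varepsilon/(2CH^{n-1})$. Now let $\eta\to0$. As $H\le4C(1+2Nd)/\varepsilon$ and $A(v)\le N$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Example \ref{ex:sharp}]
Let $E$ have center $o$. Put $e_i:=\ord_E(z_i)$ and $q:=\sum e_i\le A(E)$. The numbers $q\xi_i-e_i$ have sum $0$. Since $(\xi_2,\dots,\xi_n)$ is badly approximable, the largest of them is at least $c_1q^{-1/(n-1)}$, where $c_1>0$ depends only on $\xi$. Thus
$$a_{u,\varphi}(E)\ge\delta q+(1-\delta)\max_i\frac{q\xi_i-e_i}{\xi_i}\ge\delta q+\frac{c_1}2q^{-1/(n-1)}\ge c\,\delta^{1/n}.$$
For the last assertion, take toric divisors with $e_i/q\to\xi_i$. They have $A(E)=q$.
\end{proof}

The following proposition removes the restriction $A(E)\le N\ord_E(\m)$ for monotone sequences. It allows us to treat non-isolated singularities.

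\begin{proposition}\label{p:sequence}
Let $u^{(j)},\varphi^{(j)}$ be psh germs at $o$ with analytic singularities and uniformly bounded Lelong numbers at $o$. Let $\varepsilon\in(0,1]$, and let $\eta_j\in(0,1)$ tend to $0$. Put $a_j:=a_{u^{(j)},\varphi^{(j)}}$ and $b_j:=a_j-\eta_jA$. Assume that for each $j$, all prime divisors $E$ over some neighborhood of $o$ satisfy:

$(1)$ $a_j(E)\ge\varepsilon$;

$(2)$ if $b_{j+1}(E)\le0$, then $b_j(E)\le0$.

Then $e^{2(u^{(j)}-\varphi^{(j)})/(1-\eta_j)}$ is integrable near $o$ for all large $j$.
\end{proposition}

\begin{proof}
Let $W_j$ be the germ at $o$ of the set where this function is not locally integrable. It is the union of the centers of the components $D_i$ of a log resolution with $b_j(D_i)\le0$. By \eqref{eq:snc}, it contains the center of every $E$ with $b_j(E)\le0$. By $(2)$, the analytic germs $W_j$ decrease, so they equal a fixed germ $W$ for $j\ge j_0$. Assume that $W\ne\emptyset$, and let $I_W$ be its ideal.

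Take a log resolution of $u^{(j_0)}$, $\varphi^{(j_0)}$ and $I_W$ near $o$. Each component $D_i$ has $b_{j_0}(D_i)>0$ or $\ord_{D_i}(I_W)>0$. So there are $\delta\in(0,1-\eta_{j_0})$ and $C>0$ such that
$$b_{j_0}(E)+C\ord_E(I_W)\ge\delta A(E)$$
for all $E=D_i$. By \eqref{eq:snc}, this holds for all $E$. Fix an integer $N\ge C/\delta$ such that the Lelong numbers of all $u^{(j)},\varphi^{(j)}$ at $o$ are at most $N/n$.

Let $j\ge j_0$. Work in a neighborhood of $o$ so small that $W_j=W$, that $(1)$ and $(2)$ hold for all indices up to $j$, and that the Lelong numbers of $u^{(j)},\varphi^{(j)}$ are at most $N/n$ everywhere. Take a log resolution $\mu:Z\to X$ of $u^{(j)}$, $\varphi^{(j)}$ and $I_W$, again with components $D_i$. One component $E$ has $b_j(E)\le0$ and maps onto an irreducible component of $W$, say of codimension $k$. Since $b_{j_0}(E)\le0$,
\begin{equation}\label{eq:bad}
A(E)\le N\ord_E(I_W),\qquad a_j(E)\le\eta_jA(E).
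\end{equation}

Near a smooth point of $W$ in $\mu(E)$, choose coordinates $(x,y)\in\C^{n-k}\times\C^k$ with $W=\{y=0\}$. By Sard's theorem, a general small value $x_0$ is regular for $x\circ\mu$ on $Z$ and on all strata of $\sum D_i$. Put $S:=\{x=x_0\}$. Then $\mu^{-1}(S)\to S$ is a log resolution of the restricted data. By adjunction, the components of $D_i\cap\mu^{-1}(S)$ have the same log discrepancies and multiplicities as $D_i$.

By \eqref{eq:snc}, inequality $(1)$ therefore holds over $S$. Similarly, the inequalities $\ord_{D_i}(u^{(j)}),\ord_{D_i}(\varphi^{(j)})\le\frac NnA(D_i)$ from Lemma \ref{l:demailly} pass to all divisors over $S$. Blowing up the point $(x_0,0)$ of $S$, we see that the restrictions of $u^{(j)}$ and $\varphi^{(j)}$ have Lelong numbers at most $N$ there.

A component of $E\cap\mu^{-1}(S)$ has center $(x_0,0)$, and $I_W$ restricts to the maximal ideal of this point. So Theorem \ref{thm:uniform} on $S$ and \eqref{eq:bad} give $\eta_j\ge\kappa(k,N)\varepsilon^k$. This is false for large $j$. Hence $W=\emptyset$.
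\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Assume $(1)$, and let $E$ be a prime divisor over a small neighborhood of $o$. In a family of parallel discs transversal to $E$, with coordinate $t$, the function $|t|^{2A(E)-2}e^{2p(u-\varphi)}$ is integrable on almost every disc. On almost every disc, the circle means of $u-\varphi$ are $(\ord_E(u)-\ord_E(\varphi)+o(1))\log|t|$. Jensen's inequality then gives $A(E)+p\ord_E(u)-p\ord_E(\varphi)\ge0$. So $a_{u,\varphi}(E)\ge(1-1/p)A(E)\ge1-1/p$.

Assume $(2)$. For $m=2^j\ge4$, put $u^{(j)}:=\frac m{m+1}u_m$, $\varphi^{(j)}:=\frac m{m+1}\varphi_m$ and $\eta_j:=\frac3{m+1}$. By Lemma \ref{l:demailly}, we have $a_j(E)\ge\frac m{m+1}a_{u,\varphi}(E)\ge\varepsilon/2$, and
$$\tfrac{m+1}m\,b_j(E)=\big(1-\tfrac2m\big)A(E)+\ord_E(u_m)-\ord_E(\varphi_m)$$
is nondecreasing in $j$. By Proposition \ref{p:sequence}, $e^{2(u_m-\varphi_m)}\in L^{1/(1-2/m)}$ near $o$ for some $m$. By Lemma \ref{l:demailly} and H\"older's inequality, $e^{2(u-\varphi)}\in L^{1/(1-1/m)}$ near $o$.

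Finally, assume also that $\nu(u,o)\le N$ and $\varphi\ge N\log|z|+O(1)$. If $A(E)>2N\ord_E(\m)$, then $a_{u,\varphi}(E)\ge A(E)/2$. By Theorem \ref{thm:uniform}, $a_{u,\varphi}\ge\delta A$ on all divisors, where $\delta:=\min\{\frac12,\kappa(n,2N)\}\varepsilon^n$. Hence $e^{2(u_m-\varphi_m)}\in L^{1/(1-\delta+2/m)}$, and $e^{2(u-\varphi)}\in L^{1/(1-\delta+3/m)}$ near $o$. For large $m$, the last exponent exceeds $1+\delta$.
\end{proof}

\section{Proofs of Theorem \ref{thm:att} and Corollary \ref{cor:zariski}}

We now apply Proposition \ref{p:sequence} to the terminal models of the multiplier ideals.

\begin{proof}[Proof of Theorem \ref{thm:att}]
For $m=2^j>2p$, apply Lemma \ref{l:terminal} to $\mathfrak a=\I(2m\varphi)$ and $\alpha=p/m$. Denote the result by $\pi_j:Y_j\to X$, $G_j$, $\Theta_j$ and $u^{(j)}$. Put $\varphi^{(j)}:=p\varphi_m$ and $\eta_j:=2p/m$, and define $a_j,b_j$ as in Proposition \ref{p:sequence}.

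\emph{Step 1. The choice of $j$.} Lemma \ref{l:terminal}$(2)$ says that $a_j(E)\ge1$ for all $E$. The function $u'=p\varphi_m$ also satisfies that condition, because $A(E)\ge1$. So does $u'=u^{(j+1)}$, because $\ord_E(\varphi_{2m})\ge\ord_E(\varphi_m)$. By Lemma \ref{l:terminal}$(3)$,
$$\ord_E(u^{(j)})\le p\ord_E(\varphi),\qquad\ord_E(u^{(j)})\le\ord_E(u^{(j+1)}).$$
The first inequality bounds the Lelong numbers of $u^{(j)}$ by those of $p\varphi$. The second one and Lemma \ref{l:demailly}$(3)$ give
$$b_{j+1}(E)-b_j(E)\ge\frac pmA(E)-p\big(\ord_E(\varphi_{2m})-\ord_E(\varphi_m)\big)\ge0.$$
By \eqref{eq:snc}, the inequalities $a_j\ge1$ and $b_{j+1}\ge b_j$ also hold for prime divisors over any open subset of $X$.

Thus Proposition \ref{p:sequence} applies at every point of $X$ in the projective case, and at $o$ in the local case. By compactness, or after shrinking $X$, we can fix $j$ such that
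\begin{equation}\label{eq:gain}
e^{2(u^{(j)}-p\varphi_m)}\in L^{1/(1-2p/m)}_{\mathrm{loc}}(X).
\end{equation}
By Lemma \ref{l:demailly}$(2)$, $e^{2p(\varphi_m-\varphi)}\in L^{m/p}_{\mathrm{loc}}(X)$. Together with \eqref{eq:gain}, H\"older's inequality shows that $e^{2(u^{(j)}-p\varphi)}$ is locally integrable on $X$.

\emph{Step 2. The decomposition.} Put $Y:=Y_j$, $\pi:=\pi_j$, $D:=\frac1mG_j$, and locally $\tilde\varphi:=\varphi\circ\pi-\log|s_D|$. Since $Y$ is normal and $G_j$ is $\Q$-Cartier, we have $\varphi_m\circ\pi\le\log|s_D|+O(1)$. So $\tilde\varphi$ is locally bounded above. Up to a smooth function it is psh off $D$, hence it extends to a quasi-psh function.

Let $dV_X$ be a smooth volume form. We have $\pi^*dV_X\asymp|s_{K_{Y/X}}|^2dV_Y$ and $\Theta_j=pD-K_{Y/X}$. By Lemma \ref{l:terminal}$(1)$,
$$e^{-2p\tilde\varphi}\,dV_Y\asymp|s_{\Theta_j}|^2e^{-2p\varphi\circ\pi}\,\pi^*dV_X\asymp\pi^*\big(e^{2(u^{(j)}-p\varphi)}dV_X\big).$$
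By Step 1, this measure is locally finite.

Finally, embed a neighborhood of $y\in Y$ in an affine space. The measure $dV_Y$ dominates a positive multiple of the induced Euclidean measure, and the latter gives the ball of radius $r$ about $y$ a mass of at least $cr^{2n}$. So $|\m_y|^{-2n}$ is not integrable near $y$ with respect to $dV_Y$. Hence the Lelong number of $\tilde\varphi$ at $y$ is at most $n/p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zariski}]
Fix a smooth metric $h$ on $L$, and let $he^{-2\varphi}$ be a semipositive metric with minimal singularities. Apply Theorem \ref{thm:att} with $p\ge n/\varepsilon$. The functions $\tilde\varphi$, together with the local weights of $\pi^*h$, define the metric on $\pi^*L-D$ required in $(2)$. A nonzero section $s$ of $kL$ satisfies $\frac1k\log|s|_{h^k}\le\varphi+O(1)$. As $\varphi\circ\pi\le\log|s_D|+O(1)$, we get $\pi^*\mathrm{div}(s)\ge kD$.
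\end{proof}

\end{document}
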